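\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\def\cit{\mathbb{C}}
\def\ppit{\mathbb{P}}
\def\zit{\mathbb{Z}}
\def\vit{\mathbb{V}}
\def\wit{\mathbb{W}}
\def\cO{\mathcal{O}}
\def\cB{\mathcal{B}}
\def\cN{\mathcal{N}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cv{\mathrm{cv}}
\def\Spec{\mathrm{Spec}\,}

\newenvironment{proof}{\smallskip\noindent{\bf Proof.~}}{\hfill$\Box$\bigskip}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{\bf The algebraic points of a Frobenius manifold and Riemann's existence theorem in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}{\bf Introduction}\end{center}

Let $f$ be a convenient and nondegenerate Laurent polynomial on $(\cit^*)^n$, with global Milnor number $\mu$. Douai and Sabbah [DoSa] put a Frobenius structure on the base of a universal unfolding of $f$. Their construction is transcendental, because new critical points come from infinity. In [D1] and [D2], Douai starts instead from the subdiagram deformations, which are algebraic. The remaining directions are supplied by the unfolding theorem of Hertling and Manin [HeMa], and no function is attached to them. Which points of the resulting Frobenius manifold come from algebraic geometry? We answer this question when $f$ has $\mu$ distinct critical values. The method also solves the corresponding problem for Lefschetz pencils on an arbitrary projective manifold.

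The common setting is the following. Let $f$ be either a Laurent polynomial or the rational function defined by a Lefschetz pencil, with distinct critical values $u^o=(u_1^o,\dots,u_\mu^o)$. The vanishing cycles span a local system $\vit$ on $\cit\setminus\{u_1^o,\dots,u_\mu^o\}$. If we move the critical values to a nearby position $u$ and keep the monodromy fixed, we obtain a local system $\vit_u$. Can $f$ be deformed so as to have the critical values $u$? For $n=1$ the answer is always yes, by Riemann's existence theorem. For $n\geq 2$ there is an obstruction: $\vit_u$ must underlie a polarizable variation of Hodge structure. We call such a $u$ a {\em Hodge point}. The Hodge points form Simpson's non-abelian Hodge locus, and his non-abelian Hodge conjecture [Si, Conjecture 12.4] predicts that $\vit_u$ is of geometric origin at each of them. We show that there is no other obstruction.

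For a Laurent polynomial, the $u_i$ are the canonical coordinates of the Frobenius manifold. Each point $u$ carries a connection $G_u$, which deforms the Gauss-Manin system of $f$.\\

\noindent{\bf Theorem 1.} {\em Let $f$ be a convenient and nondegenerate Laurent polynomial in $n\geq2$ variables, with Newton polyhedron $\Delta$ and $\mu$ distinct critical values. For a point $u$ of its Frobenius manifold, close to $u^o$, the following are equivalent:\\
$1)$ $G_u$ is a subquotient of a Gauss-Manin system of some regular function on some smooth quasi-projective variety,\\
$2)$ $u$ is a Hodge point,\\
$3)$ $G_u$ is the Gauss-Manin system of a Laurent polynomial close to $f$, with Newton polyhedron $\Delta$.\\
These points form a submanifold of dimension $\sharp(\Delta\cap\zit^n)-n<\mu$.}\\

\noindent So no family of regular functions, on any variety, can produce the whole Frobenius manifold. For instance, near the small quantum cohomology of $\ppit^n$, $n\geq2$, the big quantum connection has an algebraic mirror only at the points of $H^0\oplus H^2$.\\

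\noindent{\bf Theorem 2.} {\em Let $X$ be any projective manifold of dimension $n\geq2$, $L$ a sufficiently high power of an ample line bundle, and $s_0,s_1\in H^0(X,L)$ a Lefschetz pencil whose member $s_0=0$ is smooth. For $u$ close to $u^o$, the following are equivalent:\\
$1)$ $\vit_u$ is of geometric origin,\\
$2)$ $u$ is a Hodge point,\\
$3)$ $u$ is the set of critical values of a small deformation of $(X,L,s_0,s_1)$.\\
More precisely, the critical values identify the reduced semiuniversal deformation space of $(X,L,s_0,s_1)$ with the germ of the set of Hodge points.}\\

\noindent The deformations of $X$ may be obstructed. The conditions on $L$ are explicit (Definition 1.1.2). On $\ppit^n$ they hold in every degree $d\geq n+1$. Theorem 2 is an existence statement, and the matching uniqueness statement is global.\\

\noindent{\bf Theorem 3.} {\em Consider two Lefschetz pencils of large degree (Definition 5.3.1) on two projective manifolds of the same dimension $n\geq 2$. If they have the same critical values and isomorphic local systems $\vit$, then the manifolds and the pencils are isomorphic.}\\

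\noindent We deduce the variational form of Simpson's conjecture for all these local systems (Corollary 6.2.1). We also deduce that non-abelian Hodge loci can be arbitrarily singular (Corollary 6.2.2). We do not prove the conjecture on components of the Hodge locus which contain no pencil, and we compare only the reduced structures in Theorem 2.

Simpson [Si] showed that the non-abelian Hodge locus of a projective family is analytic. Its algebraicity is studied in [EnTa], and its tangent space is expressed through the Higgs field in [HSYZ]. The fixed part theorems of [KaPa] and [EsKe] propagate the Hodge condition along algebraic families. Lam and Litt [LaLi, Conjecture 14.2.1] conjecture that geometric origin propagates as well. The closest result we know is that of Hu and Zuo [HuZu], who identify the algebraic Hodge loci of real local systems of rank two on compact curves with Hurwitz spaces. Here the rank and the weight are arbitrary, and a variety has to be produced from the Hodge condition. Theorem 3 may be compared with the generic Torelli theorems of Donagi [Don] and Green [Gre], which concern a single hypersurface.

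The proofs use a vector bundle $\cB_u$ on $\ppit^1$, modelled on the Brieskorn lattice, and the locus $W$ where $h^0(\cB_u)$ keeps its initial value. An $L^2$ argument shows that the Hodge points lie in $W$. The residue theorem gives differential equations satisfied by $W$, and these turn out to be the Euler-Jacobi relations of the pencil. We borrow the normal family argument from Deligne's finiteness theorem [Del], the rational forms from Griffiths and Batyrev, and the treatment of obstructions from the $T^1$-lifting method of Ran and Kawamata [Kaw].

Section 1 describes the pencils. Section 2 introduces $\cB$ and $W$, and section 3 constructs sections of $\cB$. Section 4 contains the Hodge theory. In section 5 we compare $W$ with the deformations of the pencil and prove Theorems 2 and 3. Theorem 1 and the other applications are in section 6.\\

\noindent{\em Notations.} We write $K$ and $\Theta_X$ for the canonical and tangent bundles of $X$, and we put $A_k=\cit[y]/(y^k)$. A {\em variation} is a polarizable complex variation of Hodge structure. A semisimple local system on a curve is {\em of geometric origin} if, on a Zariski open subset, each of its irreducible summands occurs in the cohomology of a smooth projective family.

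\section{Pencils and vanishing cohomology}

\subsection{Two classes of pencils}

Let $X$ be a connected projective manifold of dimension $n\geq2$, $L$ a line bundle and $s_0,s_1\in H^0(X,L)$. We put
$$U=\{s_0\neq0\},\quad f=s_1/s_0,\quad Y_t=\{s_1=ts_0\},\quad U_t=Y_t\cap U.$$
{\em We assume throughout that the critical points $p_1,\dots,p_\mu$ of $f$ on $U$ are nondegenerate, that the values $u_i^o=f(p_i)$ are distinct, and that $(X,L,s_0,s_1)$ belongs to one of the two classes below.}

\begin{definition} The pencil is {\em toric} if it is obtained as follows. The function $f$ is a convenient and nondegenerate Laurent polynomial with Newton polyhedron $\Delta$. The variety $X$ is a smooth projective toric variety whose fan refines the normal fan of $\Delta$, and $L$ is the line bundle defined by $\Delta$. The sections $s_0$, $s_1$ correspond to $1$ and $f$.
\end{definition}

\noindent Since $0$ is interior to $\Delta$, the open set $U$ is the torus, with coordinates $z=(z_1,\dots,z_n)$. Let $\cN_\bullet$ be the Newton filtration of $\cit[z,z^{-1}]$, normalized so that $\cN_1$ is spanned by the monomials of $\Delta$. Then $H^0(X,K\otimes L^m)=\cN_{<m}\,dz/z$.

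\begin{definition} The pencil is {\em ample} if $L$ is very ample, $Y_\infty=\{s_0=0\}$ is smooth, $\{s_0=s_1=0\}$ is smooth of codimension two, and\\
(L1) $H^q(X,\Omega^p\otimes L^m)=0$ for $q>0$, $m\geq1$ and all $p$,\\
(L2) $H^q(X,\Omega^p\otimes K\otimes L^m)=0$ for $q>0$, $m\geq2$ and all $p$,\\
(L3) $K\otimes L$ is globally generated and the multiplication
$$H^0(K\otimes L)\otimes H^0(K\otimes L^{n-1})\rightarrow H^0(K^2\otimes L^n)$$
is onto.
\end{definition}

\noindent In both classes $U$ is affine. For $t\in\cit$, the hypersurface $Y_t$ is smooth along $X\setminus U$ and transversal to its strata.

\begin{example} Conditions (L1)--(L3) hold for all high powers of an ample line bundle. By Bott's formulae they hold for $\cO(d)$ on $\ppit^n$ if $d\geq n+1$. Some positivity is needed in Theorem 2. For a pencil of cubic surfaces the monodromy is finite, so every $u\in\cit^{32}$ near $u^o$ is a Hodge point, whereas the pencils depend on $24$ parameters.
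\end{example}

\subsection{The vanishing local system}

For $u\in\cit^\mu$ put $C_u=\cit\setminus\{u_1,\dots,u_\mu\}$. For $t\in C_{u^o}$ we identify $H_{n-1}(Y_t,\cit)$ with $H^{n-1}(Y_t,\cit)$, and we denote by $Q$ the intersection form. The vanishing cycles $\delta_1,\dots,\delta_\mu$ are spheres in $U_t$. They span a local system $\vit$, whose local monodromies are
$$T_i\gamma=\gamma+\epsilon_nQ(\gamma,\delta_i)\delta_i,\qquad \epsilon_n=\pm1.$$
One has $Q(\delta_i,\delta_i)=0$ if $n$ is even and $Q(\delta_i,\delta_i)=-2\epsilon_n$ if $n$ is odd. The monodromy at infinity is quasi-unipotent.

\begin{lemma} $1)$ The classes $\delta_i$ are nonzero.\\
$2)$ $Q$ is nondegenerate on $\vit$, and $\vit$ is a variation whose Hodge filtration satisfies $F^n=0$ and $(F^p)^\perp=F^{n-p}$.\\
$3)$ $\vit$ is a direct sum of nontrivial, pairwise nonisomorphic, irreducible local systems $\vit_j$.
\end{lemma}
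\begin{proof} Some $\omega\in H^0(K\otimes L)$ does not vanish at $p_i$. For $t$ near $u_i^o$, the residue of $\omega/(s_1-ts_0)$ is a holomorphic form on $Y_t$ with a nonzero period on $\delta_i$. This gives 1).

The local system $H^{n-1}(Y_t)$ is semisimple, and $\vit^\perp$ is its invariant part. Hence it equals $\vit\oplus\vit^\perp$, and 2) follows from the theorem of the fixed part.

Each irreducible summand of $\vit$ is moved by some $T_i$. Since $T_i-1$ has rank one, it cannot move two summands. This gives 3).
\end{proof}

Let $M$ be a small polydisc centered at $u^o$. The local system $\vit$ extends uniquely to $\{(t,u)\in\cit\times M\ |\ t\in C_u\}$. We write $\vit_u$ for its restriction to $C_u$.

\begin{definition} A point $u\in M$ is a {\em Hodge point} if $\vit_u$ underlies a variation.
\end{definition}

\noindent We will use the following result [Del, Proposition 1.13]. If a local system underlies a variation, so do its irreducible summands, uniquely up to a shift of the filtration. If these summands are pairwise nonisomorphic, every variation on the local system is the direct sum of variations on the summands. In particular, $u$ is a Hodge point if $\vit_u$ is of geometric origin.

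Small deformations of the pencil are topologically trivial. If such a deformation has critical values $u$, its vanishing local system is therefore $\vit_u$, which is then of geometric origin.

\section{The Brieskorn bundle}

\subsection{Construction}

The {\em periods} of a section $\sigma$ of $\cO\otimes\vit$ are the multivalued functions $Q(\sigma,\gamma)$, with $\gamma$ flat. Near $t=u_i$ we put $x=t-u_i$ and $\delta=\delta_i$. We say that $\sigma$ has {\em order} $\geq\lambda$ there if its periods are $O(|x|^\lambda|\log|x||^N)$ in sectors, for some $N$. We say that $\sigma$ has {\em degree} $\leq\lambda$ if its periods are $O(|t|^\lambda(\log|t|)^N)$ in sectors at infinity.

Put $I=Q(\sigma,\delta)$. By the Picard-Lefschetz formula, the sections of order $>-1$ at $u_i$ are, in a flat frame, the following:
\begin{equation}
\begin{array}{lll}
n\mbox{ odd:} & \sigma=h+I\,\delta/Q(\delta,\delta), & h\mbox{ holomorphic},\ Q(h,\delta)=0,\ I\in x^{-1/2}\cO,\\[2pt]
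n\mbox{ even:} & \sigma=h+e\,I\log x\;\delta, & h\mbox{ holomorphic},\ Q(h,\delta)=I.
\end{array}
\end{equation}
Here $e\neq0$ is a constant which depends only on $n$.

\begin{definition} The {\em Brieskorn bundle} $\cB$ is the extension of $\cO\otimes\vit$ to $\ppit^1\times M$ whose sections\\
$\bullet$ along $t=u_i$ have the form (1), with $I\in x^{n/2-1}\cO$,\\
$\bullet$ along $t=\infty$ have degree $\leq-1$.\\
We denote by $c_i(\sigma)$ the coefficient of $x^{n/2-1}$ in $I$.
\end{definition}

\noindent The sheaf $\cB$ is locally free. It has frames which depend only on $x$ near $t=u_i$, and only on $t$ near $t=\infty$. The number $c_i(\sigma)$ depends on choices of signs, but a product $c_i(\sigma)c_i(\sigma')$ does not. The linear form $Q(\,\cdot\,,\delta_i)$ is determined up to a scalar by its kernel $\ker(T_i-1)$. Hence $\cB$ depends only on $n$, $u^o$ and the local system $\vit$.

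\subsection{A residue computation}

\begin{lemma} Let $\sigma$ and $\sigma'$ be of the form (1), with coefficients in a finite dimensional commutative $\cit$-algebra. Suppose that $I=x^\lambda(c+O(x))$ and $I'=x^{\lambda'}(c'+O(x))$, where $\lambda,\lambda'\in\frac n2+\zit$ are $>-1$. Put $R=Q(\nabla_x^a\sigma,\nabla_x^b\sigma')$.\\
$1)$ If $a+b\leq\lambda+\lambda'$, then $R$ is holomorphic at $x=0$.\\
$2)$ If $a+b=\lambda+\lambda'+1$, then $R-\kappa\,cc'/x$ is holomorphic, for a nonzero constant $\kappa$ depending only on $n,a,b,\lambda,\lambda'$.
\end{lemma}
\begin{proof} Suppose that $n$ is odd. Up to a holomorphic function, $R$ equals $I^{(a)}I'^{(b)}/Q(\delta,\delta)$. The product $I^{(a)}I'^{(b)}$ lies in $x^{\lambda+\lambda'-a-b}\cO$, and its first coefficient is
$$\frac{\Gamma(\lambda+1)\Gamma(\lambda'+1)}{\Gamma(\lambda+1-a)\Gamma(\lambda'+1-b)}\,cc'.$$
The factor in front of $cc'$ is nonzero because $\lambda$ and $\lambda'$ are not integers.

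Suppose that $n$ is even. Up to a holomorphic function,
$$R=e\,I^{(a)}(I'\log x)^{(b)}-e\,(I\log x)^{(a)}I'^{(b)}.$$
The logarithms cancel, and what remains lies in $x^{\lambda+\lambda'-a-b}\cO$. In case 2), exactly one of the inequalities $a>\lambda$, $b>\lambda'$ holds, say the first. Only the second term then has a pole. Since $a-\lambda-1=\lambda'-b$, its residue is $\pm e\,\lambda!\,\lambda'!\,cc'$.
\end{proof}

\subsection{The jumping locus}

Let $h^o=\dim H^0(\ppit^1,\cB_{u^o})$. By the theorem on cohomology and base change, after shrinking $M$ there is a matrix $\Phi:\cO_M^{h^o}\rightarrow\cO_M^{h'}$ which vanishes at $u^o$ and whose kernel computes $H^0(\cB)$ after every base change.

\begin{definition} The {\em jumping locus} $W\subset M$ is the analytic subspace defined by $\Phi=0$.
\end{definition}

\noindent The points of $W$ are the $u$ such that $\dim H^0(\ppit^1,\cB_u)\geq h^o$. For any map $\Spec A_{k+1}\rightarrow W$, every global section of $\cB$ over $A_k$ lifts to $A_{k+1}$.

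\begin{proposition} Let $u:\Spec A_{k+1}\rightarrow W$ be centered at $u^o$, and let $\dot u=du/dy\in A_k^\mu$. Over $A_k$, let $\sigma$ be a global section of $\cB$. Let $\rho$ be a section of $\cO\otimes\vit\otimes A_k$ on $C_{u^o}$ which, near each $u_i$, equals $\nabla_t^{n-2}\tau_i$ for a local section $\tau_i$ of $\cB$. If $j\geq0$ and $\rho$ has degree $<-j$, then
$$\sum_{i=1}^\mu\dot u_i\,u_i^j\,c_i(\sigma)c_i(\tau_i)=0\quad\mbox{in }A_k.$$
\end{proposition}
\begin{proof} Lift $\sigma$ to $A_{k+1}$. Its derivative $\nabla_y\sigma$, taken with $t$ fixed, is well defined over $A_k$ and has degree $\leq-1$. The function $R=t^jQ(\nabla_y\sigma,\rho)$ is single valued on $C_{u^o}$ and has degree $<-1$. So the sum of its residues at the points $u_i^o$ is zero.

Near $u_i$ one has $\nabla_y\sigma=\sigma'-\dot u_i\nabla_x\sigma$, where $\sigma'$ is the derivative with $x=t-u_i(y)$ fixed. The section $\sigma'$ belongs to $\cB$. Apply Lemma 2.2.1 with $\lambda=\lambda'=n/2-1$ and $b=n-2$. The term $\sigma'$ contributes no pole. The other term has residue $-\kappa\,\dot u_iu_i^jc_i(\sigma)c_i(\tau_i)$, and $\kappa$ does not depend on $i$.
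\end{proof}

\section{Sections defined by rational forms}

In this section, either $A=\cit$, or the pencil is ample and $(X_A,L,s_0,s_1)$ is a deformation of it over $A=A_k$. Forms are relative to $A$. The critical points lift uniquely, and the critical values define a map $u:\Spec A\rightarrow M$, along which we pull back $\cB$.

By the relative Poincar\'e lemma, an $n$-form on an open set $O\subset X$ has a class in $H^n(O,A)$. For $\eta\in H^0(X_A,K\otimes L^m)$ we can thus define a section $\sigma_m(\eta)$ of $\cO\otimes\vit\otimes A$ by
$$Q(\sigma_m(\eta),\gamma)=\frac1{2\pi i}\int_{\mathrm{Tub}(\gamma)}\frac{\eta}{(s_1-ts_0)^m},\qquad\gamma\in\vit_t,$$
where $\mathrm{Tub}(\gamma)$ is the Leray tube over $\gamma$. Put $\tilde\eta=\eta/s_0^m$. If $\gamma$ is a cycle of $U_t$, then
\begin{equation}
Q(\sigma_m(\eta),\gamma)=\frac1{(m-1)!}\,\partial_t^{m-1}\int_\gamma\frac{\tilde\eta}{df}.
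\end{equation}
For $\beta\in H^0(X_A,K^2\otimes L^n)$, write $\beta/s_0^n=b\,(dz_1\wedge\dots\wedge dz_n)^2$ in local coordinates at $p_i$, and put
$$\langle\beta\rangle_i=\frac{b(p_i)}{\det(\partial^2f/\partial z_k\partial z_l)(p_i)}\in A.$$
This does not depend on the coordinates.

\subsection{Behaviour at the critical values}

\begin{lemma} Near $u_i$ one has $\sigma_m(\eta)=\nabla_t^{m-1}\tau_i(\eta)$ for a local section $\tau_i(\eta)$ of $\cB$. For $\omega\in H^0(K\otimes L)$ and $\eta\in H^0(K\otimes L^{n-1})$,
$$c_i(\sigma_1(\omega))\,c_i(\tau_i(\eta))=b_n\langle\omega\eta\rangle_i,$$
where $b_n\neq0$ depends only on $n$.
\end{lemma}
\begin{proof} Choose cycles $\gamma_1=\delta_i,\gamma_2,\dots$ of $U_t$ which lift a basis of $\vit_t$. Their span in $H_{n-1}(U_t)$ is stable under the local monodromy at $u_i$. So we may define $\tau_i(\eta)$ near $u_i$ by giving it the periods $\frac{1}{(m-1)!}\int_{\gamma_l}\tilde\eta/df$. The first equality then follows from (2).

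Let $D$ be a small disc around $u_i^o$, and let $O=f^{-1}(D)\subset U$. Assume first that $A=\cit$. For any holomorphic $n$-form $\tilde\eta$ on $O$, the integrals $\int_\gamma\tilde\eta/df$ have order $>-1$ [AGV, Part III]. In Morse coordinates, where $f=u_i^o+\sum z_l^2$ and $\tilde\eta=a\,dz_1\wedge\dots\wedge dz_n$, one has
$$\int_{\delta_i}\frac{\tilde\eta}{df}=x^{n/2-1}\Big(\tfrac12\mathrm{vol}(S^{n-1})\,a(0)+O(x)\Big).$$
This proves the lemma for $A=\cit$.

In general, $U_A$ is the trivial deformation of the smooth affine variety $U$, so that $f_A=f+\sum_{l\geq1}y^lf_l$. The manifold $O$ is Stein and contains only one critical point. Every holomorphic function on $O$ is therefore the sum of a constant and of $v(f)$, for some holomorphic vector field $v$. By induction on $l$, a product of automorphisms $\exp(y^lv_l)$ transforms $f_A-u_i$ into $f-u_i^o$. These automorphisms act trivially on cohomology with coefficients in $A$. After applying them, write $\tilde\eta=\sum y^l\eta_l$. The integrals become $\sum y^l\int_\gamma\eta_l/df$, taken on the fiber $f=u_i^o+x$, and the lemma follows by linearity.
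\end{proof}

\subsection{Behaviour at infinity}

\begin{lemma} $1)$ For an ample pencil, $\sigma_m(\eta)$ has degree $\leq-m$.\\
$2)$ For a toric pencil, $\sigma_m(g\,dz/z)$ has degree $\leq\alpha-m$ if $g\in\cN_\alpha$ and $0\leq\alpha<m$.
\end{lemma}
\begin{proof} 1) The hypersurface $Y_\infty$ is smooth. A tube over a cycle of $Y_\infty$ can thus be used for all large $t$, and one expands the integrand in powers of $1/t$.

2) Let $I(t)$ be the integral of $(g\,dz/z)/df$ over the cycle vanishing along a generic half-line issued from $u_i^o$. Let $J(\tau)=\int e^{-\tau t}I(t)dt$ be its Laplace transform along this half-line, that is, the integral of $e^{-\tau f}g\,dz/z$ over the thimble. On the Brieskorn lattice, the Newton filtration is the Malgrange-Kashiwara filtration at $\tau=0$ [DoSa, Theorem 4.5]. Hence $J(\tau)=O(|\tau|^{-\alpha}|\log\tau|^N)$ as $\tau\rightarrow0$.

At infinity, $I$ has a convergent expansion in terms $t^{\beta-1}(\log t)^l$ with $\beta$ rational. A leading term with $\beta>\alpha$ would make $J$ equivalent to a nonzero multiple of $\Gamma(\beta)\tau^{-\beta}(\log\tau)^l$. So $I$ has degree $\leq\alpha-1$. The cycles obtained from $\mu$ parallel half-lines span $\vit$, and we conclude by (2).
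\end{proof}

\subsection{Two consequences}

\begin{corollary} Let $u:\Spec A_{k+1}\rightarrow W$ be centered at $u^o$.\\
$1)$ Suppose that the pencil is ample and that $u$ modulo $y^k$ is the set of critical values of a deformation over $A_k$. Then
\begin{equation}
\sum_i\dot u_i\,u_i^j\,\langle\beta\rangle_i=0\qquad\mbox{for all }\beta\in H^0(X_{A_k},K^2\otimes L^n)\mbox{ and }0\leq j\leq n-2.
\end{equation}
$2)$ Suppose that the pencil is toric and $k=1$. Then $\sum_i\dot u_i\,\langle g\,(dz/z)^2\rangle_i=0$ for all $g\in\cN_{<n-1}$.
\end{corollary}
\begin{proof} Apply Proposition 2.3.2 to $\sigma=\sigma_1(\omega)$ and $\rho=\sigma_{n-1}(\eta)$, using Lemmas 3.1.1 and 3.2.1. In case 2), take $\omega=dz/z$ and $\eta=g\,dz/z$. In case 1), we get (3) for $\beta=\omega\eta$. By (L1) and (L2), the three spaces of sections in (L3) commute with base change. By Nakayama's lemma, the products $\omega\eta$ thus generate $H^0(X_{A_k},K^2\otimes L^n)$.
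\end{proof}

\begin{corollary} Every global section of $\cB_{u^o}$ takes its values in $F^{n-1}$.
\end{corollary}
\begin{proof} Let $\sigma$ be such a section, and let $\eta\in H^0(K\otimes L^{n-1})$. The function $Q(\sigma,\sigma_{n-1}(\eta))$ is entire by Lemma 2.2.1 1), and it tends to $0$ at infinity. So it vanishes. Since $(F^1)^\perp=F^{n-1}$, it is enough to know that the $\sigma_{n-1}(\eta)$ span $F^1\vit_t$.

For an ample pencil this is Griffiths' theorem, which holds under (L1) [Voi, Theorem 6.5].

For a toric pencil, Batyrev's theorem [Bat, \S\S8--9] says that the residues of the forms $g(f-t)^{-m}dz/z$, with $g\in\cN_{<m}$, span the step $F^{n-m}$ of the lowest weight part of $H^{n-1}(U_t)$. This lowest weight part is the image of $H^{n-1}(Y_t)$. The orthogonal projection $H^{n-1}(Y_t)\rightarrow\vit_t$ factors through it, because the vanishing cycles lie in $U_t$. The projection is a surjective morphism of Hodge structures, so it maps $F^1$ onto $F^1$.
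\end{proof}

\section{The Hodge points lie in the jumping locus}

Let $u^{(m)}$ be a sequence of Hodge points converging to $u^o$. We equip the curves $C_{u^{(m)}}$ with their complete hyperbolic metrics. These converge on compact sets to the hyperbolic metric of $C_{u^o}$. Recall that a period map is Lipschitz for this metric, with a constant which depends only on the period domain [GrSch].

\subsection{Convergence of the Hodge filtrations}

\begin{lemma} After passing to a subsequence, there are variations on the $\vit_{u^{(m)}}$, with Hodge filtrations $F_m$ and Hodge metrics $h_m$, such that\\
$1)$ on compact subsets of $C_{u^o}$, $F_m$ converges to $F$ and $h_m$ converges to a Hodge metric for $F$, with all derivatives,\\
$2)$ $F_m^n=0$ and $(F_m^p)^\perp=F_m^{n-p}$.
\end{lemma}
\begin{proof} Consider one irreducible summand $\vit_j$. Its flat Hermitian form is unique up to a real factor. By irreducibility, the Hodge types of a variation on it form an interval. After shifting, rescaling and passing to a subsequence, all the period maps therefore take their values in the same period domain.

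Fix a base point $t_0$ and loops representing the $T_i$. Their hyperbolic lengths are bounded, so the operator norms of the $T_i^{\pm1}$ for $h_m(t_0)$ are bounded. By Burnside's theorem, finitely many words in the $T_i$ span $\mathrm{End}(\vit_{j,t_0})$. Every bounded set of endomorphisms thus has bounded $h_m(t_0)$-norms. The determinant of $h_m(t_0)$ is fixed by the Hermitian form. It follows that the $h_m(t_0)$, and hence the Hodge structures at $t_0$, stay in a compact set.

By Ascoli's theorem, a subsequence of the period maps converges on compact subsets of the universal cover of $C_{u^o}$. The limit is holomorphic, horizontal and equivariant, so it is a variation on $\vit_j$. By uniqueness it is $F$, after a shift. Taking the direct sum over $j$ gives 1), and $F_m^n=0$.

Finally, $p\mapsto(F_m^{n-p})^\perp$ is the Hodge filtration of the dual variation, transported by $Q$. On each $\vit_j$ it is therefore a shift of $F_m$. It also converges to $F$, so the shifts are zero for large $m$.
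\end{proof}

\subsection{Square integrable sections}

Let $r$ be an integer such that all the eigenvalues of the local monodromies, including that at infinity, are $r$-th roots of unity. Fix $0<\varepsilon<1/(2\mu r)$. Write the hyperbolic metric of $C_u$ as $\varrho_u|dt|^2$, and put
$$\varphi_u=\varepsilon\log\Big(\varrho_u\prod_i|t-u_i|^4\Big).$$
Then $i\partial\bar\partial\varphi_u$ is a fixed positive multiple of the hyperbolic area form. For $u=u^{(m)}$, let $\cH_m$ be the space of holomorphic sections $\sigma$ of $F_m^{n-1}$ on $C_u$ such that
$$\|\sigma\|_m^2=\int_{C_u}|\sigma|_{h_m}^2e^{-\varphi_u}\,i\,dt\wedge d\bar t<+\infty.$$
Define $\cH_\infty$ and $\|\ \|_\infty$ in the same way, using $u^o$, $F$ and the limit metric.

\begin{lemma} One has $H^0(\cB_{u^o})\subset\cH_\infty$ and $\cH_m\subset H^0(\cB_{u^{(m)}})$.
\end{lemma}
\begin{proof} Since period maps are Lipschitz, the Hodge norm of a nonzero flat section is bounded above and below by powers of the logarithm, in sectors near each puncture. Up to such powers, the Hodge norm of a section is thus the size of its periods. Again up to such powers, $e^{-\varphi_u}$ behaves like $|x|^{-2\varepsilon}$ at $u_i$ and like $|t|^{-(4\mu-2)\varepsilon}$ at infinity. The exponents which can occur in the periods lie in $\frac1r\zit$. By the choice of $\varepsilon$, a holomorphic section has finite norm if and only if it has order $>-1$ at each $u_i$ and degree $\leq-1$. With Corollary 3.3.2, this gives the first inclusion.

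Let $\sigma\in\cH_m$. Near $u_i$ it has the form (1). Suppose that $I=x^\lambda(c+O(x))$ with $c\neq0$ and $\lambda<n/2-1$. The integer $b=2\lambda+1$ satisfies $0\leq b\leq n-3$. By transversality, $\nabla_x^b\sigma$ lies in $F_m^1$, which is orthogonal to $F_m^{n-1}$. So $Q(\sigma,\nabla_x^b\sigma)=0$. But this function has a pole by Lemma 2.2.1 2). Hence $I\in x^{n/2-1}\cO$.
\end{proof}

\begin{theorem} Every Hodge point close enough to $u^o$ belongs to $W$.
\end{theorem}
\begin{proof} It is enough to show that $\dim\cH_m\geq h^o$ for large $m$, for a subsequence as in Lemma 4.1.1.

Since $F_m^n=0$, the bundle $F_m^{n-1}$ has semipositive curvature for $h_m$ (Griffiths). The curvature of $h_me^{-\varphi_u}$ is thus bounded below by a fixed positive multiple of the hyperbolic form. H\"ormander's theorem [Dem, VIII.6.1] gives a constant $C$, independent of $m$, with the following property. For every square integrable $(1,1)$-form $v$ with values in $F_m^{n-1}$, the minimal solution of $\bar\partial(w\,dt)=v$ satisfies $\|w\|_m\leq C\|v\|_m$. The norm of $v$ is computed with the hyperbolic metric.

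Let $\theta>0$. The space $H^0(\cB_{u^o})$ is finite dimensional and the hyperbolic metric is complete. So there is a smooth function $\chi$, with compact support in $C_{u^o}$, such that
$$\|(1-\chi)\sigma\|_\infty\leq\theta\|\sigma\|_\infty\quad\mbox{and}\quad\|\bar\partial(\chi\sigma\,dt)\|_\infty\leq\theta\|\sigma\|_\infty$$
for all $\sigma\in H^0(\cB_{u^o})$. Let $\pi_m$ be the orthogonal projection onto $F_m^{n-1}$. By Lemma 4.1.1, for large $m$ we have
$$\|\pi_m(\chi\sigma)\|_m\geq(1-2\theta)\|\sigma\|_\infty\quad\mbox{and}\quad\|\bar\partial(\pi_m(\chi\sigma)\,dt)\|_m\leq2\theta\|\sigma\|_\infty.$$
Let $w$ be the minimal solution for $v=\bar\partial(\pi_m(\chi\sigma)dt)$. The linear map $\sigma\mapsto\pi_m(\chi\sigma)-w$ sends $H^0(\cB_{u^o})$ to $\cH_m$. It is injective as soon as $2\theta(1+C)<1$.
\end{proof}

\section{Comparison of the jumping locus with the deformations of the pencil}

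We write $\cv$ for the map which sends a deformation of the pencil to its critical values. By section 1.2 and Theorem 4.2.2, we have inclusions of germs of sets at $u^o$:
\begin{equation}
\mbox{image of }\cv\ \subset\ \{u\ |\ \vit_u\mbox{ is of geometric origin}\}\ \subset\ \{\mbox{Hodge points}\}\ \subset\ W.
\end{equation}
We now show that $W$ is contained in the image of $\cv$.

\subsection{Toric pencils}

Here the deformations are the Laurent polynomials of $\cN_1$ which are close to $f$.

\begin{theorem} For a toric pencil, the four germs in (4) coincide. They form a submanifold of dimension $\sharp(\Delta\cap\zit^n)-n$, which is less than $\mu$.
\end{theorem}
\begin{proof} Evaluation at the $p_i$ identifies the Jacobi algebra $A_f$ with $\cit^\mu$. Let $\alpha_1\leq\dots\leq\alpha_\mu$ be the spectrum of $f$. We use the following facts from [K] and [DoSa, \S4]. The image $\cN_\alpha A_f$ of $\cN_\alpha$ has dimension $\sharp\{i\ |\ \alpha_i\leq\alpha\}$. One has $\alpha_i+\alpha_{\mu+1-i}=n$ and $\alpha_\mu=n$. The kernel of $\cN_1\rightarrow A_f$ has the basis $z_l\,\partial f/\partial z_l$, $1\leq l\leq n$. Hence
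$$d:=\dim\cN_1A_f=\sharp(\Delta\cap\zit^n)-n<\mu\quad\mbox{and}\quad\dim\cN_{<n-1}A_f=\mu-d.$$

The differential of $\cv$ at $f$ is $g\mapsto(g(p_i))_i$, which has rank $d$. So $W$ contains a submanifold of dimension $d$ lying in the image of $\cv$. On the other hand, the numbers $\langle(dz/z)^2\rangle_i$ are nonzero. Corollary 3.3.1 2) therefore imposes $\mu-d$ independent linear conditions on the Zariski tangent space of $W$. So $W$ is contained in a submanifold of dimension at most $d$, and the two submanifolds are equal.
\end{proof}

\subsection{Ample pencils}

Let $(X_A,L,s_0,s_1)$ be a deformation of an ample pencil over $A=A_k$. Let $\Sigma$ be the bundle of $A$-linear differential operators of order $\leq1$ on $L$. It is an extension of the relative tangent bundle by $\cO$. The extensions of the deformation to $A[\epsilon]$, with $\epsilon^2=0$, are classified by
$$T^1_A=\mathbb{H}^1\big(X_A,\ \Sigma\rightarrow L\oplus L\big),\qquad P\mapsto(Ps_0,Ps_1),$$
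where $\Sigma$ is placed in degree $0$ (compare [Ser, 3.3]). The variation of the critical values is a map $d\cv:T^1_A\rightarrow A^\mu$. The next lemma is a converse to the Euler-Jacobi theorem, in the style of [GrHa, 5.4].

\begin{lemma} The map $d\cv$ is injective. Its image consists of the $\xi\in A^\mu$ such that
$$\sum_i\xi_i\,u_i^j\,\langle\beta\rangle_i=0\qquad\mbox{for all }\beta\in H^0(X_A,K^2\otimes L^n)\mbox{ and }0\leq j\leq n-2.$$
\end{lemma}
\begin{proof} On $X_A\times\ppit^1$, the $1$-jet of $t_0s_1-t_1s_0$ is a section of $(\Sigma^*\otimes L)\boxtimes\cO(1)$. This bundle has rank $n+1$. The zero scheme $Z$ of the section consists of the $\mu$ points $(p_i,u_i)$, and it is \'etale over $A$. Twisting the Koszul complex by $L\boxtimes\cO(1)$ gives a resolution of $(L\boxtimes\cO(1))|_Z$, with terms
$$\cK_l=(\wedge^l\Sigma\otimes L^{1-l})\boxtimes\cO(1-l),\qquad0\leq l\leq n+1,$$
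placed in degree $-l$. Let $\cK'$ be the subcomplex $\cK_1\rightarrow\cK_0$, and let $\cK''$ be the quotient. Trivializing by $t_0s_0$ along $Z$, we get an exact sequence
$$\mathbb{H}^{-1}(\cK'')\rightarrow\mathbb{H}^0(\cK')\rightarrow A^\mu\rightarrow\mathbb{H}^0(\cK'').$$

Projecting to $X_A$ shows that $\mathbb{H}^0(\cK')=T^1_A$. Near $p_i$ a deformation is given by $(s_0+\epsilon a_0,s_1+\epsilon a_1)$, and the critical value varies by $((a_1-fa_0)/s_0)(p_i)$. So the middle map is $d\cv$.

The sheaf $\cK_2$ has no cohomology. For $l\geq3$, condition (L2) and Serre duality give $H^q(\wedge^l\Sigma\otimes L^{1-l})=0$ for $q<n$. This holds first on $X$, and then on $X_A$ by induction on $k$. Hence $\cK_l$ has cohomology only in degree $n+1$. It follows that $\mathbb{H}^{-1}(\cK'')=0$ and that $\mathbb{H}^0(\cK'')$ is a submodule of $H^{n+1}(\cK_{n+1})$.

The latter module is the $A$-dual of $H^0(K^2\otimes L^n)\otimes H^0(\ppit^1,\cO(n-2))$. By the compatibility of the trace with the local residues of a Koszul complex ([GrHa, 5.4], [Har, III]), the image of $\xi$ takes on $\beta\otimes t^j$ the value
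$$\pm\sum_i\mathrm{Res}_{(p_i,u_i)}\left[\begin{array}{c}\xi_i\,t^j\,b\;dz\wedge dt\\ f-t,\ \partial_1f,\dots,\partial_nf\end{array}\right]=\pm\sum_i\xi_i\,u_i^j\,\langle\beta\rangle_i.$$
\end{proof}

Let $(S,o)$ be the base of a semiuniversal deformation of $(X,L,s_0,s_1)$. It may be singular and nonreduced. By Artin's theorem [Art], it can be chosen algebraic.

\begin{theorem} For an ample pencil, $\cv:(S,o)\rightarrow(M,u^o)$ is a closed embedding, and the four germs in (4) coincide.
\end{theorem}
\begin{proof} By Lemma 5.2.1 for $A=\cit$, the map $\cv$ is injective on the Zariski tangent space of $S$. So it is a closed embedding. Let $\mathcal{I}$ be the ideal of its image.

Suppose that the germ of $W$ is not contained in this image, as a set. Then there is a holomorphic arc $u(y)$ in $W$, with $u(0)=u^o$, along which $\mathcal{I}$ generates the ideal $(y^k)$ for some finite $k\geq1$. Choose $g\in\mathcal{I}$ such that $g(u(y))$ has order exactly $k$.

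Modulo $y^k$, the arc factors through $S$. It thus defines a deformation of the pencil over $A=A_k$, with critical values $u(y)$. By Corollary 3.3.1 1) and Lemma 5.2.1, the vector $\dot u\in A^\mu$ lies in the image of $d\cv$. So this deformation extends to $A[\epsilon]$, with critical values $u+\epsilon\dot u$. By versality, the extension is induced by a map $\Spec A[\epsilon]\rightarrow S$. Therefore
$$0=g(u+\epsilon\dot u)=g(u(y))+\epsilon\,\frac{d}{dy}\,g(u(y))\quad\mbox{in }A_k[\epsilon].$$
But the derivative has order $k-1$. This is a contradiction.
\end{proof}

\noindent Theorem 2 is now proved.

\subsection{Reconstruction of the pencil}

Put $b(X)=h^0(\Theta_X)+h^0(\wedge^2\Theta_X)$.

\begin{definition} An ample pencil has {\em large degree} if (L2) also holds for $m=1$, and if $L=L_1\otimes L_2$ with the following properties. First, $h^0(L_2)>2b(X)$. Second, $X\subset\ppit(H^0(L)^*)$ is the zero set of the $2\times2$ minors of the matrix of the multiplication $H^0(L_1)\otimes H^0(L_2)\rightarrow H^0(L)$.
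\end{definition}

\noindent This holds for $L=L_1^d$ when $L_1$ is very ample and $d$ is large. Indeed $X$ is then a linear section of a Veronese variety, which is defined by such minors.

\begin{theorem} Let $(X,L,s_0,s_1)$ and $(X',L',s_0',s_1')$ be pencils of large degree and of the same dimension $n$. If they have the same critical values and $\vit\simeq\vit'$, they are isomorphic.
\end{theorem}
\begin{proof} {\em Step 1: the tangent space $\mathcal{T}$ of $W$ at $u^o$ is the image of $d\cv$.} One inclusion follows from Corollary 3.3.1 and Lemma 5.2.1.

For the other, let $\sigma\in H^0(\cB_{u^o})$. By Corollary 3.3.2, $\sigma$ is a family of holomorphic $(n-1)$-forms on the $Y_t$. Consider the $n$-form $dt\wedge\sigma$ on the blow-up $\tilde X$ of the base locus. It is square integrable near the singular fibers, so it extends across them. It has at most a simple pole along $Y_\infty$. Since $K_{\tilde X}(Y_\infty)$ is the pull-back of $K\otimes L$, we get $\sigma=\sigma_1(\omega)$ for some $\omega\in H^0(K\otimes L)$. By (L1), $\omega$ extends to any first order deformation of the pencil, and so does $\sigma$. Hence $\Phi$ vanishes on such a deformation.

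{\em Step 2: the linear system.} Twist the Koszul complex of Lemma 5.2.1 by $L\boxtimes\cO$ instead of $L\boxtimes\cO(1)$. The term $l=1$ now has no cohomology, and the terms $l\geq2$ have cohomology only in degree $n+1$. The same proof shows that $a\mapsto((a/s_0)(p_i))_i$ embeds $H^0(L)$ in $\cit^\mu$. It also shows that the image $E$ is defined by the equations of Lemma 5.2.1 for $0\leq j\leq n-1$. In other words,
$$E=\{\xi\in\cit^\mu\ |\ \xi\in\mathcal{T}\mbox{ and }(u_i^o\xi_i)_i\in\mathcal{T}\}.$$
The space $W$ depends only on $(n,u^o,\vit)$, so the two pencils give the same $E$. Thus $X$ and $X'$ are nondegenerate subvarieties of the same projective space $\ppit(E^*)$. They have the same critical points, given by the $\mu$ coordinates. They also have the same sections $s_0=(1,\dots,1)$ and $s_1=u^o$. It remains to see that $X=X'$.

{\em Step 3: the quadrics.} Twist the Koszul complex by $L^2\boxtimes\cO$. Among its terms of index $l\geq1$, only the term $l=2$ can have cohomology in degree $l-1$, namely $H^0(\wedge^2\Sigma)$. The sections of $L^2$ which vanish at all the $p_i$ thus form a space of dimension at most $h^0(\wedge^2\Sigma)\leq b(X)$.

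By symmetry we may assume that $b(X)\leq b(X')$. Write $L'=L_1'\otimes L_2'$ as in Definition 5.3.1, and fix nonzero $a_1,a_2\in H^0(L_1')$. For $0\neq v\in H^0(L_2')$, the products $a_1v$ and $a_2v$ are nonzero elements of $E=H^0(X,L)$. Let $\phi_v\in\cit(X)$ be their quotient. The minor
$$q(v,w)=(a_1v)(a_2w)-(a_1w)(a_2v)$$
is a quadric which vanishes on $X'$, hence at the $p_i$. For $v,w\neq 0$, it vanishes on $X$ if and only if $\phi_v=\phi_w$. By the bound above, the subspace $N_v=\{w\ |\ q(v,w)|_X=0\}$ has codimension at most $b(X)$. Since $h^0(L_2')>2b(X)$, any two subspaces $N_v$ and $N_{v'}$ share a nonzero vector. So $\phi_v=\phi_{v'}$ for all $v,v'$, and all the minors vanish on $X$. This gives $X\subset X'$, and equality follows from the dimensions.
\end{proof}

\noindent This is Theorem 3.

\section{Applications}

\subsection{Frobenius manifolds}

Let $f$ be as in Theorem 1. The multiplication by $f$ on $A_f$ is regular. The Frobenius type structure attached to $f$ therefore has a universal deformation, whose base is the canonical Frobenius manifold of $f$ [D2, Example 2.2.2]. The eigenvalues of $R_0$ identify this base with $M$. The deformation is an integrable connection on a free module with basis $\varepsilon=(\varepsilon_1,\dots,\varepsilon_\mu)$, of matrix
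$$-(\tau B_0(u)+B_\infty)\frac{d\tau}{\tau}+\tau\sum_iC^{(i)}(u)\,du_i.$$
We denote by $G_u$ its restriction to $u$, which is a $\cit[\tau,\tau^{-1}]\langle\partial_\tau\rangle$-module. The Gauss-Manin systems of a regular function $g$ on a smooth variety are the modules $(\cH^kg_+\cO)[\partial_t^{-1}]$, where $\tau=\partial_t$ and $\partial_\tau=-t$. The module $G_{u^o}$ is the one attached to $f$, for $k=0$.

\begin{theorem} Conditions $1)$, $2)$ and $3)$ of Theorem 1 are equivalent.
\end{theorem}
\begin{proof} Clearly 3) implies 1).

Assume 1). Let $N_u$ be the $\cit[t]\langle\partial_t\rangle$-module generated by $\varepsilon$, with the relations
$$(\partial_t\varepsilon)(t-B_0(u))=\varepsilon(B_\infty-1).$$
Then $N_u[\partial_t^{-1}]=G_u$, and $N_u$ is a connection of rank $\mu$ on $C_u$. Together with the equations $\partial_{u_i}\varepsilon=(\partial_t\varepsilon)C^{(i)}$, these connections form the second structure connection of $M$, which is flat [Dub]. The local system of $N_u$ is thus the isomonodromic deformation of that of $N_{u^o}$.

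Inverting $\partial_t$ is an exact functor on holonomic modules. It kills $\cit[t]$, and it sends the other simple modules to pairwise nonisomorphic simple modules. Now $\vit$ injects into $H^{n-1}(U_t)$, which is the generic local system of $\cH^0f_+\cO$. Each $\vit_j$ is nontrivial, so it is a constituent of the local system of $N_{u^o}$. Hence $\vit_{j,u}$ is a constituent of the local system of $N_u$. By 1), it is then a constituent of the generic local system of some $\cH^kg_+\cO$. The latter underlies a graded-polarizable variation of mixed Hodge structure. So $\vit_{j,u}$ underlies a variation on a Zariski open subset of $C_u$. This variation extends to $C_u$, because the monodromy around the missing points is trivial [Sch, 4.11]. This gives 2).

Assume 2). By Theorem 5.1.1, there is a Laurent polynomial $g\in\cN_1$, close to $f$, with critical values $u$. Its Gauss-Manin system and $G_u$ are both regular at $\tau=0$. They have the same exponential factors at $\tau=\infty$. The Stokes data of the first are given by the Lefschetz thimbles [Ph], so they are locally constant in $g$. Those of the second are locally constant in $u$, since the deformation is integrable [Sab]. The two agree at $g=f$, $u=u^o$. Hence the two connections are isomorphic, which is 3).
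\end{proof}

\noindent Together with Theorem 5.1.1, this completes the proof of Theorem 1.

\begin{corollary} Let $V$ be a toric Fano manifold of dimension $n\geq2$. Let $a^o\in H^0(V)\oplus H^2(V)$ be a point at which the quantum multiplication by $c_1(V)$ has simple eigenvalues. Normalize the quantum connection so that its grading operator is half the degree. For $a\in H^*(V)$ close to $a^o$, the quantum connection at $a$ is a subquotient of a Gauss-Manin system if and only if $a\in H^0(V)\oplus H^2(V)$.
\end{corollary}
\begin{proof} Let $\Delta$ be the convex hull of the primitive generators of the fan of $V$. By the mirror theorem [Ir], the quantum connection at a point of $H^0\oplus H^2$ is the Gauss-Manin system of a nondegenerate Laurent polynomial with Newton polyhedron $\Delta$. Near $a^o$, the big quantum connection is its universal deformation. So $H^0\oplus H^2$ lies in the submanifold of Theorem 1. Both have dimension $b_2(V)+1=\sharp(\Delta\cap\zit^n)-n$.
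\end{proof}

\subsection{Non-abelian Hodge loci}

\begin{corollary} Let $B$ be a smooth connected algebraic variety and $u:B\rightarrow\cit^\mu$ a morphism whose coordinates are everywhere distinct. Let $\wit$ be a local system on $\{(t,b)\ |\ t\in C_{u(b)}\}$. Assume that $\wit_{b_0}$ is the local system $\vit$ of a toric or ample pencil with critical values $u(b_0)$. Assume also that $\wit_b$ underlies a variation for all $b$ near $b_0$. Then $\wit_b$ is of geometric origin for every $b\in B$.
\end{corollary}
\begin{proof} Let $(S,o)$ be the algebraic family of pencils of section 5.1 or 5.2. After an \'etale base change, we may assume that all its members have $\mu$ distinct labelled critical values, so that $\cv$ is a morphism. Let $B'$ be the connected component of $B\times_{\cit^\mu}S$ which contains $(b_0,o)$. By Theorems 5.1.1 and 5.2.2, the image of $B'$ in $B$ contains a neighborhood of $b_0$. It therefore contains a dense Zariski open set.

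Over $B'$, the pull-back of $\wit$ and the vanishing local system of the family agree on one fiber. Since $B'$ is connected, they agree on every fiber. This proves the assertion for $b$ in the image of $B'$.

For any other $b$, choose a smooth curve mapping to $B$, with a point above $b$ whose complement lifts to $B'$. Then $\wit_b$ is the local system of nearby cycles of the geometric family at this point. It is of geometric origin by semistable reduction and the weight spectral sequence.
\end{proof}

\begin{corollary} Let $(Z,z)$ be the complex analytic germ defined by any singularity of finite type over $\zit$. There is a Lefschetz pencil of curves on a surface whose germ of Hodge points is isomorphic to $(Z_{\rm red},z)$, up to smooth factors.
\end{corollary}
\begin{proof} By Vakil's theorem [Va], there is a surface $X$ with very ample canonical bundle whose deformation space is $(Z,z)$ up to smooth factors. Take a Lefschetz pencil in $L=K^d$, with $d$ large. The obstruction to extending $L$ along a deformation of $X$ depends only on $c_1(L)$, and it vanishes because $K$ extends. The sections extend because $H^1(L)=0$. So $S$ is smooth over the deformation space of $X$, and Theorem 5.2.2 applies.
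\end{proof}

\end{document}
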